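\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\begin{document}

\title{Graph states are universal or classically simulable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a dichotomy for every class of graphs. Either every quantum state can
be obtained, exactly and with positive probability, by single-qubit
measurements on a graph state of the class, or all measurement-based quantum
computations on the class can be simulated classically in randomized
polynomial time. This is the statement of Geelen's simulation conjecture with
arbitrary measurements in place of the Pauli measurements that define
vertex-minors. We use
a multivariate recursion with toggled loops, of which only truncations are
computed. The algorithm needs no decomposition or representation of its input.
\end{abstract}

\section{Introduction}

A graph $G=(V,E)$ defines a quantum state $|G\rangle$ with one qubit per
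vertex. A \emph{measurement-based computation} measures these qubits one at a
time, in bases that may depend on the earlier outcomes. The amplitudes of its
outcomes are given by the multivariate polynomial
\[
S(G)=\sum\nolimits_{A\subseteq V}(-1)^{e(A)}\prod\nolimits_{a\in A}x_{a},
\]
where $e(A)$ is the number of edges inside $A$.

On square grids, these computations have the full power of a quantum computer
[RB]. For another class of graphs, one asks two questions. Is the class
\emph{universal}, in the sense that every quantum state can be prepared from
one of its members [VMDB]? Is it \emph{simulable}, in the sense that a
classical computer can sample the outcomes in polynomial time? We take
universality in its stochastic form (see [Mor+]): the preparation must be
exact, and must succeed with positive probability.

Van den Nest, D\"{u}r, Vidal and Briegel [VDVB] compared the two properties.
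Classes of bounded rank-width are not universal, and they showed that these
classes are simulable. Simulable classes of unbounded rank-width were found
next: the planar codes [BR, BGL], and recently the circle graphs [Har+, HMPC].
Each of these algorithms relies on a special structure, either a tree
decomposition or a representation by free fermions. This leaves the general
problem: is the failure of universality \emph{by itself} a reason for
efficient simulation?

Its best known formulation is \emph{Geelen's simulation conjecture} ([McC],
Section 1.4; see also [HMPC, GS]). It says that a class is simulable if some
graph $H$ is not a vertex-minor of any of its members. Taking a vertex-minor
amounts to preparing $|H\rangle$ by Pauli measurements and local Clifford
operations [DW].

\bigskip

We solve the problem for arbitrary measurements (Theorem 15):

\begin{center}
\emph{Every class of graphs that is not universal is simulable.}
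\end{center}

Thus one missing state, on any number of qubits, suffices for a polynomial
time algorithm. The class need not be closed under any operation. The
algorithm also evaluates $S(G)$ exactly.

The theorem does not prove Geelen's conjecture in its original form, because
it is a stronger assumption to forbid $|H\rangle$ under all measurements than
under Pauli measurements only. It does reduce the conjecture to a question in
which no algorithm appears (Question 18). It covers all the classes listed
above. It also covers the bounded-rank perturbations of circle graphs, which
are the conjectured building blocks of vertex-minor-closed classes [McC, GS],
even when the perturbation is not given.

\bigskip

The method resembles Courcelle's work on the interlace polynomial [Cou], whose
terminology we use. He
attaches indeterminates to the vertices, includes among the configurations a
set of vertices whose loops are \emph{toggled}, and observes that toggling acts
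on the polynomial by a substitution. He derives recursive definitions from the
static one. As the polynomial has exponential size, he computes only its
\emph{truncations}.

We treat $S(G)$ in a similar way. Eliminating a vertex from a truncation of degree
$K$ requires coefficients of degree $K+1$, so the recursion does not close. In
[Cou], bounded clique-width and logic supply a closed family of auxiliary
polynomials. Here the missing state does so. It forces an algebraic relation
among the coefficients of degree at most $K$. We can learn this relation from
the values already computed. Since toggling is a substitution, the same
relation gives the coefficients of degree $K+1$.

Several ideas are borrowed. Draisma and Kuttler [DKu] and Draisma and
Eggermont [DE] use equations of tensor varieties to express most coordinates
rationally in the others, in proofs of Noetherianity. Lemma 5 is an algebraic
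analogue of the Sauer--Shelah lemma [Sau]. Lemma 6 finds an equation by
counting dimensions, as in [HS]. Interpolation on a random line is from [Lip],
and the passage from amplitudes to samples is due to Bravyi, Gosset and Liu
[BGL].

Plan of the article: 2. Definitions and basic facts, 3. The multivariate
amplitude polynomial, 4. Specializations to known classes, 5. Computation of
amplitudes and simulation of measurements, 6. Conclusion, 7. References, 8.
Appendix: binary codes and the Ising model.

\section{Definitions and basic facts}

Graphs are finite, simple and undirected. They have no loops, except those
created by toggling: $G\nabla X$ is obtained from $G$ by adding a loop at each
vertex of $X$ that has none, and removing the loop at each vertex of $X$ that
has one. The number $e(A)$ counts the edges and loops of the induced subgraph
$G[A]$.

We write $\mathcal{P}(R)$ for the set of subsets of $R$, $\triangle$ for
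symmetric difference, and $A+a$ for $A\cup\{a\}$. We let $N(A)$ be the set of
vertices having an odd number of neighbours in $A$, so that
$N(A\triangle C)=N(A)\triangle N(C)$. The \emph{cut-rank} $\rho(X)$ is the rank
over GF(2) of the $X\times(V-X)$ submatrix of the adjacency matrix.

A polynomial is \emph{multi-affine} if it has degree at most 1 in each
indeterminate. We put $x_{A}=\prod_{a\in A}x_{a}$.

\bigskip

\textit{Graph states and measurements}

\bigskip

A \emph{state} on a set $R$ is a nonzero vector of $\mathbf{C}^{\mathcal{P}(R)}$,
up to a scalar. The \emph{graph state} $|G\rangle$ is $A\mapsto(-1)^{e(A)}$.
For $R\subseteq V$ and a family $\varphi$ of functions
$\varphi_{v}:\{0,1\}\rightarrow\mathbf{C}$, $v\in V-R$, the \emph{vector left
on} $R$ is
\[
A\longmapsto\sum_{B\subseteq V-R}(-1)^{e(A\cup B)}\prod_{v\in B}\varphi
_{v}(1)\prod_{v\in V-R-B}\varphi_{v}(0)\qquad(A\subseteq R).
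\]
If it is nonzero, it is the state of $R$ after single-qubit measurements
outside $R$ whose outcomes are the linear forms $\varphi_{v}$, and these
outcomes have positive probability. We then say that $G$ \emph{yields} this
state. For $R=\varnothing$ the vector is a number, the \emph{amplitude}
$Am(G,\varphi)$.

A class is \emph{universal} if every state on every finite set is yielded by
one of its graphs, up to renaming the qubits. A graph $H$ is a
\emph{measurement minor} of $G$ if $G$ yields $|H\rangle$ up to single-qubit
unitaries.

A \emph{strategy} is a polynomial time procedure that reads $G$ and the outcomes
obtained so far, and names an unmeasured vertex and a nonzero pair
$(\alpha,\beta)\in\mathbf{Q}(i)^{2}$. The outcomes 0 and 1 correspond to the
forms $(\alpha,\beta)$ and $(-\overline{\beta},\overline{\alpha})$, which are
orthogonal and have the same norm. Every measurement basis can be approximated
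by these. A strategy defines a distribution of outcomes on $\{0,1\}^{V}$. A
class is \emph{simulable} if, for every strategy, this distribution can be
sampled within total variation distance $\varepsilon$ in time polynomial in
$|V|$ and $\log(1/\varepsilon)$.

\bigskip

\textit{Local complementation}

\bigskip

\emph{Local complementation} at $a$ complements the subgraph induced by the
neighbours of $a$. Graphs related by a sequence of such operations are
\emph{locally equivalent}. A \emph{vertex-minor} of $G$ is an induced subgraph
of a graph locally equivalent to $G$. Locally equivalent graphs have the same
cut-rank function [Oum], and their states differ by a tensor product of
single-qubit unitaries [VDD].

\bigskip

\textit{Algebraic independence}

\bigskip

We use the following standard facts about polynomials $f_{1},\ldots,f_{m}$
over $\mathbf{C}$. Their transcendence degree equals the generic rank of their
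Jacobian matrix. It also equals the dimension of the Zariski closure of the
image of the map $(f_{1},\ldots,f_{m})$. If they are algebraically independent,
this image contains a nonempty Zariski open set, hence is dense in
$\mathbf{C}^{m}$ for the usual topology.

\section{The multivariate amplitude polynomial}

\textbf{Definition 1}: \textit{The amplitude polynomial and its toggles.}

\bigskip

We let $S(G)=\sum_{A\subseteq V}(-1)^{e(A)}x_{A}$. For $U\subseteq V$ and
$A\subseteq V-U$ we let
\[
F_{U}^{A}=S\bigl(G[U]\nabla(N(A)\cap U)\bigr).
\]
This is a multi-affine polynomial in the $x_{u}$, $u\in U$. For $C\subseteq V$
we denote by $\sigma_{C}$ the substitution $[x_{u}:=-x_{u}$ for all
$u\in N(C)]$.

\bigskip

\textbf{Lemma 2}: Let $A,C,R\subseteq V-U$ and $a\in V-U-A$. We have:

(1) $F_{\varnothing}^{A}=1$ and $F_{V}^{\varnothing}=S(G)$;

(2) $\sigma_{C}(F_{U}^{A})=F_{U}^{A\triangle C}$;

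(3) $S(G[U\cup R])=\sum_{D\subseteq R}(-1)^{e(D)}x_{D}F_{U}^{D}$;

(4) $F_{U+a}^{A}=F_{U}^{A}+\sigma_{A}(x_{a})\cdot F_{U}^{A+a}$.

\bigskip

\textbf{Proof}: (1) is clear. Toggling the loops of $X$ multiplies the monomial
$x_{B}$ by $(-1)^{|B\cap X|}$. Hence $F_{U}^{A}=\sigma_{A}(S(G[U]))$, and (2)
follows from $\sigma_{C}\sigma_{A}=\sigma_{A\triangle C}$.

For $D\subseteq R$ and $B\subseteq U$ we have
$e(D\cup B)\equiv e(D)+e(B)+|B\cap N(D)|$ modulo 2, which gives (3). We get (4)
by applying $\sigma_{A}$ to (3) with $R=\{a\}$. $\square$

\bigskip

By (3), the polynomials $F_{U}^{A}$ with $|A|\leq K$ are, up to sign, the
coefficients of the truncation of $S(G)$ to degree $K$ in the indeterminates of
$V-U$.

\subsection{Free sets}

A set $R\subseteq V$ is \emph{free} if the $2^{|R|}$ polynomials $F_{V-R}^{A}$,
$A\subseteq R$, are algebraically independent over $\mathbf{C}$.

We write $\Psi_{R}(x)$ for the vector left on $R$ by the forms
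$\varphi_{v}=(1,x_{v})$. By Lemma 2(3), its coordinates are
$(-1)^{e(A)}F_{V-R}^{A}(x)$. Hence $R$ is free iff the image of $\Psi_{R}$ is
dense in $\mathbf{C}^{\mathcal{P}(R)}$.

\bigskip

\textbf{Lemma 3}: (1) If $R$ is not free and $U\subseteq V-R$, then the
polynomials $F_{U}^{A}$, $A\subseteq R$, are algebraically dependent.

(2) A subset of a free set is free. A free set of an induced subgraph of $G$ is
free in $G$.

\bigskip

\textbf{Proof}: (1) Take a relation among the $F_{V-R}^{A}$ and put $x_{v}:=0$
for $v\notin U$. Both parts of (2) follow from (1) by contraposition. $\square$

\bigskip

Density only gives approximations of a prescribed state. With more qubits we
reach it exactly.

\bigskip

\textbf{Proposition 4}: Let $R$ be a free set of size $m+2^{m}$, and let
$R_{1}\subseteq R$ have size $m$. Then $G$ yields every state on $R_{1}$.

\bigskip

\textbf{Proof}: Let $R_{2}=R-R_{1}$. A vector $T\in\mathbf{C}^{\mathcal{P}(R)}$
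defines a map $\widehat{T}:\mathbf{C}^{R_{2}}\rightarrow
\mathbf{C}^{\mathcal{P}(R_{1})}$ by
\[
\widehat{T}(y)(A)=\sum\nolimits_{B\subseteq R_{2}}T(A\cup B)\,y_{B}.
\]
Every multi-affine map is of this form. Both spaces have dimension $2^{m}$, and
we identify them. Given $\psi\in\mathbf{C}^{\mathcal{P}(R_{1})}$, let $T_{0}$
satisfy $\widehat{T_{0}}(y)=\psi+y$. By the implicit function theorem, the
equation $\widehat{T}(y)=\psi$ has a solution $y$ for every $T$ close enough to
$T_{0}$. Since $R$ is free, one such $T$ equals $\Psi_{R}(x)$ for some $x$.
Then $\Psi_{R_{1}}(x,y)=\widehat{T}(y)=\psi$. $\square$

\subsection{Reduction formulas}

In this subsection $k\geq1$, and $G$ has no free set of size $k$. We put
\[
K=5k,\qquad d=2^{K},\qquad r=\sum\nolimits_{j<k}\tbinom{K}{j}.
\]
We have $r\leq3^{k-1}\sum_{j}\binom{K}{j}3^{-j}=3^{k-1}(4/3)^{K}$. By induction
on $k$, we also have $(5k+1)3^{k-1}\leq7^{k}<(3/2)^{5k}$. Hence
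\begin{equation}
(K+1)\,r<d,\qquad\text{and so}\qquad(d+1)^{r}<2^{d}. \tag{$*$}
\end{equation}

\textbf{Lemma 5}: If $R\subseteq V-U$ and $|R|=K$, then the family
$(F_{U}^{A})_{A\subseteq R}$ has transcendence degree at most $r$.

\bigskip

\textbf{Proof}: Let $D\subseteq R$ with $|D|\geq k$, and let $Q\subseteq D$ have
size $k$. By Lemma 3(1), there is $A_{0}\subseteq Q$ such that $F_{U}^{A_{0}}$
is algebraic over the $F_{U}^{A}$ with $A\subseteq Q$, $A\neq A_{0}$.

We apply the field automorphism $\sigma_{A_{0}\triangle D}$. By Lemma 2(2), it
replaces the index $A$ by $D-(A\triangle A_{0})$. This set is $D$ if $A=A_{0}$,
and is a proper subset of $D$ otherwise. So $F_{U}^{D}$ is algebraic over the
polynomials indexed by proper subsets of $D$. By induction on $|D|$, the whole
family is algebraic over its $r$ members indexed by sets of size less than $k$.
$\square$

\bigskip

An algebraic equation determines a value only up to a choice of root. For
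computing, we need equations of degree 1 in each unknown.

\bigskip

\textbf{Lemma 6}: Let $f_{1},\ldots,f_{d}$ be multi-affine polynomials over
$\mathbf{Q}$, in any number of indeterminates, of transcendence degree at most
$r$. There is a nonzero multi-affine $h\in\mathbf{Q}[t_{1},\ldots,t_{d}]$ such
that $h(f_{1},\ldots,f_{d})=0$.

\bigskip

\textbf{Proof}: Let $s\leq r$ be the transcendence degree. Choose a point and an
$s\times s$ minor of the Jacobian matrix that is nonzero at this point. Keep the
$s$ indeterminates of the minor, and give the others their values at the point.
We obtain multi-affine polynomials $g_{1},\ldots,g_{d}$ in $s$ indeterminates,
still of transcendence degree $s$.

The closure of the image of $g$ is contained in that of $f$. Both are
irreducible of dimension $s$, so they are equal. Hence $f$ and $g$ satisfy the
same polynomial relations.

The $2^{d}$ products $\prod_{j\in J}g_{j}$ have degree at most $d$ in each of
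$s$ indeterminates. They lie in a space of dimension $(d+1)^{s}$, and are
linearly dependent by $(*)$. So the products $\prod_{j\in J}f_{j}$ are linearly
dependent over $\mathbf{C}$. As their coefficients are rational, they are
linearly dependent over $\mathbf{Q}$. $\square$

\bigskip

For $R\subseteq V-U$ of size $K$, let $I(U,R)$ be the vector space of
multi-affine polynomials over $\mathbf{Q}$, in indeterminates $t_{A}$ for
$A\subseteq R$, that vanish under $[t_{A}:=F_{U}^{A}]$.

\bigskip

\textbf{Proposition 7}: From the space $I(U,R)$ one can compute multi-affine
polynomials $p$ and $q$ in the indeterminates $t_{A}$, $A\subsetneq R$, such
that for every $a\in V-U-R$:

(1) $q\bigl((F_{U}^{A+a})_{A\subsetneq R}\bigr)\cdot F_{U}^{R+a}
=p\bigl((F_{U}^{A+a})_{A\subsetneq R}\bigr)$;

(2) the polynomial $q\bigl((F_{U}^{A+a})_{A\subsetneq R}\bigr)$ is not zero.

\bigskip

\textbf{Proof}: By Lemmas 5 and 6, $I(U,R)\neq0$. We order the multi-affine
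monomials by degree, breaking ties in a fixed way. Let $h$ be the unique monic
element of $I(U,R)$ whose leading monomial is least. It has minimum degree and
is not constant. Let $t_{A_{0}}$ be the first indeterminate that occurs in it,
and let $C=A_{0}\triangle R$.

Let $h^{\prime}$ be obtained from $h$ by renaming each $t_{A}$ into
$t_{A\triangle C}$. Applying $\sigma_{C}$ to the relation $h$ shows that
$h^{\prime}\in I(U,R)$. Since $t_{R}$ occurs in $h^{\prime}$, we can write
$h^{\prime}=q\cdot t_{R}-p$, where $q\neq0$ and neither $p$ nor $q$ contains
$t_{R}$. The degree of $q$ is less than that of $h$, so $q\notin I(U,R)$. Thus
\[
q\bigl((F_{U}^{A})_{A}\bigr)\cdot F_{U}^{R}=p\bigl((F_{U}^{A})_{A}\bigr),
\qquad q\bigl((F_{U}^{A})_{A}\bigr)\neq0.
\]
Applying the automorphism $\sigma_{\{a\}}$ gives (1) and (2). $\square$

\bigskip

The space $I(U,R)$ involves only indices of size at most $K$, and so do the
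arguments of $p$ and $q$ in (1). But the index $R+a$ has size $K+1$. This is
what closes the recursion of Lemma 2(4).

\bigskip

\textbf{Proposition 8}: A class is universal iff its graphs have free sets of
unbounded size.

\bigskip

\textbf{Proof}: The ``if'' direction follows from Lemma 3(2) and Proposition 4.

Assume that no graph of the class has a free set of size $k$. Let $G$ be in the
class and $|R|=K$. The families $\varphi$ with all $\varphi_{v}(0)\neq0$ are
dense, so every vector left on $R$ is a limit of multiples of vectors
$\Psi_{R}(x)$. By Lemma 5, these vectors lie in an algebraic set of dimension at
most $r+1$, which is less than $d$ by $(*)$. Up to isomorphism there are
countably many pairs $(G,R)$ with $R$ ordered. Countably many proper algebraic
subsets do not cover $\mathbf{C}^{d}$. Hence some state on $K$ qubits is never
yielded. $\square$

\section{Specializations to known classes}

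We now bound the size of free sets for the known simulable classes and for
some larger ones. The proofs only count parameters. They are not needed in
Section 5.

\subsection{Bounded rank-width}

We call $R$ \emph{well-linked} if $\rho(X)\geq\min\{|R\cap X|,|R-X|\}$ for every
$X\subseteq V$. We refer to [OS] for this notion and for rank-width.

\bigskip

\textbf{Lemma 9}: Every free set is well-linked. If $G$ has rank-width at most
$w$, where $w\geq1$, then its free sets have size at most $3w$.

\bigskip

\textbf{Proof}: The matrix with entries $(-1)^{|B\cap N(A)|}$, for $A\subseteq X$
and $B\subseteq V-X$, has $2^{\rho(X)}$ distinct rows. Write a vector left on
$R$ as a matrix indexed by $\mathcal{P}(R\cap X)\times\mathcal{P}(R-X)$. It is
obtained from the first matrix by multiplications on the left and on the right,
so its rank is at most $2^{\rho(X)}$. If $R$ is free, one of these matrices has
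full rank. This gives the first assertion.

If $|R|\geq2$, every rank-decomposition has an edge with at least $|R|/3$
elements of $R$ on each side. This gives the second one. $\square$

\subsection{Circle graphs and their perturbations}

Let $Z$ be a finite linearly ordered set of \emph{points}, partitioned into
\emph{blocks} of three points. For disjoint sets $X,Y\subseteq Z$ of even size,
let $\langle X,Y\rangle$ be the parity of the number of pairs
$(x,y)\in X\times Y$ with $x>y$. It is symmetric, and additive in each argument.
If $X$ and $Y$ are pairs, it equals 1 iff they cross as chords.

A \emph{triple graph} is a graph with a partition of its vertices into
\emph{parts} $V_{b}$, one for each block $b$, and with a set $c(v)\subseteq b$ of
size 0 or 2 for each $v\in V_{b}$. We require that two vertices $u,v$ in
different parts be adjacent iff $\langle c(u),c(v)\rangle=1$. The edges inside a
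part are arbitrary. Each part has cut-rank at most 2. A \emph{circle graph},
that is, an intersection graph of chords, is a triple graph whose parts are
singletons.

A graph $G$ is a \emph{rank-}$p$ \emph{perturbation} of $G^{\prime}$ if the sum of
their adjacency matrices over GF(2) agrees outside the diagonal with a symmetric
matrix of rank at most $p$.

\bigskip

We work in the exterior algebra $\Lambda(Z)$ over $\mathbf{C}$ with generators
$\theta_{x}$, $x\in Z$. We write $\theta_{X}$ for the product over $X$ in
increasing order. Let $\mathcal{G}(Z)$ be the closure of the set of elements
$c\cdot\exp(Q)$, where $c\in\mathbf{C}$ and $Q$ is homogeneous of degree 2. Its
dimension is at most $1+\binom{|Z|}{2}$.

For a function $w$ on the even subsets of a block $b$, we define a linear map
$L_{w}:\Lambda(Z)\rightarrow\Lambda(Z-b)$. For $Y\subseteq b$ and
$\mu\in\Lambda(Z-b)$, it sends $\theta_{Y}\mu$ to $w(Y)\mu$ if $|Y|$ is even, and
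to 0 otherwise. The next lemma is a form of the known fact that even functions
of three bits are realized by matchgates in the sense of [Val].

\bigskip

\textbf{Lemma 10}: $L_{w}$ maps $\mathcal{G}(Z)$ into $\mathcal{G}(Z-b)$.

\bigskip

\textbf{Proof}: Let $b=\{1,2,3\}$. Write $Q=Q_{0}+Q_{b}+\sum_{j\in b}\theta_{j}
\ell_{j}$, where $Q_{b}$ involves only $b$, and where $Q_{0}$ and the linear
forms $\ell_{j}$ do not involve $b$. The terms of $\exp(Q)$ that have even degree
in the generators of $b$ sum to
\[
\exp(Q_{0})\Bigl(1+Q_{b}-\sum\nolimits_{j<l}\theta_{j}\theta_{l}\ell_{j}\ell
_{l}\Bigr).
\]
Hence $L_{w}(\exp Q)=\exp(Q_{0})(c+Q_{1})$, where $c\in\mathbf{C}$ and $Q_{1}$ is
a linear combination of the $\ell_{j}\ell_{l}$. We have $Q_{1}^{2}=0$, because
there are only three forms $\ell_{j}$. If $c\neq0$, the result is
$c\cdot\exp(Q_{0}+Q_{1}/c)$. If $c=0$, it is a limit of such elements. The lemma
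follows by linearity and continuity. $\square$

\bigskip

\textbf{Proposition 11}: Let $G$ be locally equivalent to a rank-$p$
perturbation of a triple graph $G^{\prime}$. Then a free set of $G$ meets at most
$2p+11$ parts.

\bigskip

\textbf{Proof}: Let $R$ consist of $k\geq1$ vertices in distinct parts. We show
that the vectors left on $R$ lie in an algebraic set of dimension at most
$12k^{2}2^{p}$. For $k=2p+12$ this is less than $2^{k}$, so $R$ is not free, and
Lemma 3(2) gives the result. Local equivalence changes the set of these vectors
by an invertible linear map, so we may assume that $G$ is itself the
perturbation.

Suppose first that $G=G^{\prime}$. For $A\subseteq V$, let $X_{b}$ be the symmetric
difference of the sets $c(v)$, $v\in A\cap V_{b}$, and let
$\tau=\sum_{b<b^{\prime}}\langle X_{b},X_{b^{\prime}}\rangle$. Then
\[
e(A)\equiv\tau+\sum\nolimits_{b}e(A\cap V_{b})\pmod 2,\qquad
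\theta_{\bigcup_{b}X_{b}}=(-1)^{\tau}\prod\nolimits_{b}\theta_{X_{b}}.
\]
Let $\Omega$ be the sum of the $\theta_{X}$ over all even sets $X\subseteq Z$. It
equals $\exp(\sum_{x<y}\theta_{x}\theta_{y})$, because a skew-symmetric matrix of
even order with entries 1 above the diagonal has Pfaffian 1.

For a family $\varphi$ on $V$, let $w_{b}(Y)$ be the sum of the terms of
$Am(G[V_{b}],\varphi)$ that correspond to subsets of $V_{b}$ with $X_{b}=Y$. By the
two equalities above, $Am(G,\varphi)$ is obtained by applying all the maps
$L_{w_{b}}$ to $\Omega$. The coordinates of a vector left on $R$ are such
amplitudes, where $\varphi_{v}$ is $(1,0)$ or $(0,1)$ for $v\in R$.

We first apply the maps of the parts that avoid $R$. By Lemma 10, we get an
element of $\mathcal{G}(Z^{\prime})$ with $|Z^{\prime}|=3k$. Each of the other $k$
parts contributes two functions $w_{b}$, hence eight numbers. The vector left on
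$R$ is a fixed polynomial function of these data. So it lies in an algebraic cone
$\mathcal{Y}$ of dimension at most $1+\binom{3k}{2}+8k\leq12k^{2}$. This remains
true if the form $(0,1)$ at each $v\in R$ is multiplied by a scalar.

In the general case, let $M$ be the matrix of the perturbation, with entries read
as the integers 0 and 1. Put $\gamma(A)=\sum_{u,v\in A}M_{uv}$ modulo 4. Then
\[
(-1)^{e_{G}(A)}=(-1)^{e_{G^{\prime}}(A)}\;i^{\gamma(A)}\prod\nolimits_{v\in
A}(-i)^{M_{vv}}.
\]
If $B$ is in the kernel of $M$ over GF(2), then
$\gamma(A\triangle B)=\gamma(A)+\gamma(B)$. So the Fourier transform of
$i^{\gamma}$ is supported on one coset of the annihilator of this kernel. That is,
$i^{\gamma}$ is a linear combination of at most $2^{p}$ characters
$A\mapsto(-1)^{|A\cap X|}$. Each resulting term only changes the weights of single
vertices. Hence every vector left on $R$ by $G$ is a sum of $2^{p}$ elements of
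$\mathcal{Y}$. $\square$

\subsection{Structure relative to one well-linked set}

A bound on free sets needs a description of the graph only as seen from one
well-linked set at a time. Different descriptions need not fit together.

\bigskip

\textbf{Corollary 12}: Let $s>(p+2)(2p+11)$. Assume that, for every well-linked
set $R$ of size $s$, the graph $G$ is locally equivalent to a rank-$p$
perturbation of a triple graph in which no part contains more than half of $R$.
Then $G$ has no free set of size $s$.

\bigskip

\textbf{Proof}: A free set $R$ of size $s$ would be well-linked by Lemma 9. Each
part has cut-rank at most $p+2$ in $G$, so it contains at most $p+2$ elements of
$R$. Then $R$ meets more than $2p+11$ parts, contrary to Proposition 11.
$\square$

\bigskip

A \emph{split} is a bipartition of $V$ of cut-rank at most 1 whose two sides have
at least two vertices.

\bigskip

\textbf{Corollary 13}: Assume that every induced subgraph of $G$ without a split
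is a rank-$p$ perturbation of a circle graph. Then the free sets of $G$ have size
at most $2p+11$.

\bigskip

\textbf{Proof}: Let $R$ be free. Partition $V$ into as few parts as possible, each
having cut-rank at most 1 and containing at most one element of $R$. Call a
vertex \emph{active} if it has a neighbour outside its part. Choose a
representative in each part, active if possible, and let $G_{0}$ be the subgraph
induced by the representatives. Two vertices of different parts are adjacent iff
both are active and their representatives are adjacent.

A split of $G_{0}$ would give a bipartition of $V$ of cut-rank at most 1. By Lemma
9, one side would contain at most one element of $R$, and we could merge its
parts. So $G_{0}$ has no split, and is a rank-$p$ perturbation of a circle graph.

We give each active vertex the chord of its representative, and also its row and
column in the matrix of the perturbation. We give the other vertices the empty
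set and zero rows and columns. This presents $G$ as a rank-$p$ perturbation of a
triple graph, and Proposition 11 applies. $\square$

\bigskip

For example, Geelen proved that a graph with no split and no vertex-minor
isomorphic to the wheel $W_{5}$ is a circle graph or has at most 8 vertices
([Gee]; see also [DKr]). So Corollary 13 applies, with $p=8$, to the graphs that
exclude $W_{5}$.

\section{Computation of amplitudes and simulation of measurements}

We write $n=|V|$. Numbers are in $\mathbf{Q}(i)$, and time is counted in bit
operations.

\bigskip

\textbf{Theorem 14}: There is a randomized algorithm with the following property.
Given $k\geq1$, a graph $G$ with no free set of size $k$, a family $\varphi$ of
total bit length $b$, and $\delta>0$, it outputs the exact value of
$Am(G,\varphi)$ with probability at least $1-\delta$. It runs in time
\[
2^{O(2^{5k})}\cdot n^{5k}\cdot(n+b+\log(1/\delta))^{O(1)}.
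\]

\textbf{Theorem 15}: Every class of graphs that is not universal is simulable, and
its amplitudes can be computed exactly in randomized polynomial time.

\bigskip

\textbf{Corollary 16}: For every graph $H$, the class of graphs that do not have
$H$ as a measurement minor is simulable.

\bigskip

The corollary is immediate, because this class does not yield $|H\rangle$. We
prove the two theorems in turn.

\subsection{Computing truncations}

We keep $K=5k$ and $d=2^{K}$, and we let $M=2^{d}$ be the number of multi-affine
monomials in $d$ indeterminates. We first show how to evaluate $S(G)$ at a point
$z\in\mathbf{Q}(i)^{V}$.

Let $L$ be the least power of 2 that is at least $(2M+n+1)\,d\,n^{K+2}/\delta$. We
choose $\xi_{1},\ldots,\xi_{M},\eta$ independently and uniformly in
$\{1,\ldots,L\}^{V}$. Our \emph{evaluation points} are
\[
\xi_{1},\ \ldots,\ \xi_{M},\ z+\eta,\ z+2\eta,\ \ldots,\ z+(n+1)\eta.
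\]
The first $M$ points serve to learn the reduction formulas, and the others to
interpolate.

We enumerate $V$ as $a_{1},\ldots,a_{n}$ in any order, and let
$U_{j}=\{a_{1},\ldots,a_{j}\}$. \emph{Table} $j$ consists of the values of
$F_{U_{j}}^{A}$ at the evaluation points, for all $A\subseteq V-U_{j}$ with
$|A|\leq K$. All entries of Table 0 are 1.

To pass from Table $j$ to Table $j+1$, put $U=U_{j}$ and $a=a_{j+1}$. We perform
steps (i) and (ii) for every $R\subseteq V-U-a$ of size $K$, and then step (iii).

\bigskip

(i) We compute the space of multi-affine polynomials that vanish at the $M$ vectors
$(F_{U}^{A}(\xi_{l}))_{A\subseteq R}$, $1\leq l\leq M$. It is the kernel of an
$M\times M$ integer matrix obtained from Table $j$. We take it for $I(U,R)$, and
derive $p$ and $q$ as in Proposition 7.

(ii) At each evaluation point, we compute the value of $F_{U}^{R+a}$ by Proposition
7(1). The arguments of $p$ and $q$ are in Table $j$.

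(iii) We compute Table $j+1$ by Lemma 2(4).

\bigskip

Table $n$ gives the values at $s=1,\ldots,n+1$ of the polynomial
$s\mapsto S(G)(z+s\eta)$, which has degree at most $n$. We interpolate, and output
its value at $s=0$. If an operation is undefined, we stop with output 0.

\bigskip

\textbf{Lemma 17}: With probability at least $1-\delta$, all the tables are computed
correctly.

\bigskip

\textbf{Proof}: Fix a pair $(j,R)$. The true space $I(U,R)$, and the polynomials
$p,q$ derived from it, depend on $G$ and not on the random choices. We consider two
bad events, defined in terms of the true values of the $F_{U}^{A}$. We bound their
probabilities by the Schwartz--Zippel lemma [Sch]: a nonzero polynomial of degree
$\Delta$ vanishes with probability at most $\Delta/L$ if its arguments are
independent and each is uniform on $L$ values.

The first event is that the kernel in (i), which always contains $I(U,R)$, is
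larger. Let $m=M-\dim I(U,R)$. Among the $M$ squarefree products of the $F_{U}^{A}$,
$A\subseteq R$, there are $m$ linearly independent polynomials $P_{1},\ldots,P_{m}$.
Then $\det(P_{l^{\prime}}(\xi_{l}))_{l,l^{\prime}\leq m}$ is a nonzero polynomial in
the coordinates of $\xi_{1},\ldots,\xi_{m}$, of degree at most $Mdn$. If it does not
vanish, the matrix in (i) has rank $m$ and its kernel is $I(U,R)$. So the first event
has probability at most $Mdn/L$.

The second event is that the polynomial of Proposition 7(2) vanishes at an
evaluation point. This polynomial is nonzero and has degree at most $dn$. The
coordinates of each evaluation point are independent and uniform on $L$ values. So
the second event has probability at most $(M+n+1)dn/L$.

There are at most $n^{K+1}$ pairs $(j,R)$. By the choice of $L$, no bad event occurs
with probability at least $1-\delta$. In that case every table is correct, by
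induction on $j$. $\square$

\bigskip

\textbf{Proof of Theorem 14}: Let $C=\{v\mid\varphi_{v}(0)=0\}$, and let
$z_{v}=\varphi_{v}(1)/\varphi_{v}(0)$ for $v\notin C$. By Lemma 2(3),
\[
Am(G,\varphi)=(-1)^{e(C)}\prod_{v\in C}\varphi_{v}(1)\prod_{v\notin C}\varphi
_{v}(0)\cdot F_{V-C}^{C}(z).
\]
The last factor is the value of $S(G[V-C])$ at a point obtained from $z$ by changing
signs. By Lemma 3(2), the graph $G[V-C]$ has no free set of size $k$. We apply the
above algorithm to it, and Lemma 17 bounds the probability of error.

We now bound the time of a run in which no bad event occurs. Every number produced in
(ii) or (iii) is the value, at an evaluation point, of a multi-affine polynomial with
coefficients $\pm1$. In lowest terms, it has bit length polynomial in $n+b+\log L$.
Thus the sizes do not accumulate from one table to the next. There are at most
$n^{K+1}$ linear systems, each of order $M$, and their entries are products of at most
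$d$ such numbers. This gives the stated bound. We stop any run that exceeds it.
$\square$

\subsection{From amplitudes to samples}

The usual way of sampling is to compute marginal probabilities, but this is already
\#P-hard for planar codes [BGL]. The method of [BGL] uses amplitudes only. We recall
its proof in our setting.

\bigskip

\textbf{Proof of Theorem 15}: By Proposition 8, there is $k$ such that no graph of the
class has a free set of size $k$. So Theorem 14 computes the amplitudes in polynomial
time.

Fix a graph $G$ and a strategy. For $0\leq t\leq n$, let $\pi_{t}$ be the distribution
on $\{0,1\}^{V}$ obtained by following the strategy for $t$ measurements, and measuring
the remaining qubits in the standard basis. Then $\pi_{0}$ is uniform, and $\pi_{n}$ is
the distribution to be sampled.

A string $s\in\{0,1\}^{V}$, read as a list of outcomes, determines the vertices
$v_{1},v_{2},\ldots$ that the strategy names, and their bases. Let $s^{\prime}$ be $s$
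with the bit of $v_{t}$ flipped. The first $t$ vertices and bases depend only on the
bits of $v_{1},\ldots,v_{t-1}$, so they are the same for $s$ and $s^{\prime}$. Hence the
pairs $\{s,s^{\prime}\}$ partition $\{0,1\}^{V}$. Moreover,
\[
\pi_{t-1}(s)+\pi_{t-1}(s^{\prime})=\pi_{t}(s)+\pi_{t}(s^{\prime}),
\]
because the two sides express the squared norm of the same vector, left on $v_{t}$, in
two orthonormal bases.

Given a sample $s$ of $\pi_{t-1}$, we choose between $s$ and $s^{\prime}$ with
probabilities proportional to $\pi_{t}(s)$ and $\pi_{t}(s^{\prime})$. By the above
equality, the result is a sample of $\pi_{t}$. Up to a common factor, these two
probabilities are the squared moduli of two amplitudes $Am(G,\varphi)$.

Starting from a uniform string, we thus sample $\pi_{n}$ with $2n$ calls to Theorem 14
and $n$ tosses of biased coins. We allow an error probability of $\varepsilon/(3n)$ for
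each call and for each toss. The total variation distance is then at most
$\varepsilon$. $\square$

\bigskip

\textit{Remark on the exponent.} If a class misses one state on $m$ qubits, we can take
$k=m+2^{m}$ by Proposition 4. If it misses a nonempty open set of states on $m$ qubits,
we can take $k=m$. The constant $2^{O(2^{5k})}$ is very large, and the specialized
algorithms cited in the introduction remain much faster where they apply.

\section{Conclusion}

No class of graph states is both unable to prepare some state and hard to simulate. The
converse of Theorem 15 fails for a trivial reason: a universal class becomes simulable if
its graphs are padded with exponentially many isolated vertices. For classes closed under
measurement minors, there are only two cases. Either the class contains all graphs, and
has the full power of quantum computation by [RB], or it is simulable by Corollary 16.

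For classes closed under vertex-minors, the following question remains open.

\bigskip

\textbf{Question 18}: Is there, for every graph $H$, an integer $k$ such that every graph
with a free set of size $k$ has a vertex-minor isomorphic to $H$?

\bigskip

By Proposition 8 and Theorem 15, a positive answer implies Geelen's simulation conjecture.
The answer is positive if $H$ is a circle graph, since the graphs that exclude $H$ then have
bounded rank-width [GKMW]. It is positive for $W_{5}$ by Corollary 13. For general $H$, it
would suffice to prove a structure theorem of the local kind assumed in Corollary 12, which
is modelled on the program described in [McC]. Neither a global decomposition nor an
algorithm to find one would be required.

\section{References}

[BGL] S. Bravyi, D. Gosset, Y. Liu, How to simulate quantum measurement without computing
marginals, Phys. Rev. Lett. \textbf{128} (2022) 220503.

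\medskip\noindent
[BR] S. Bravyi, R. Raussendorf, Measurement-based quantum computation with the toric code
states, Phys. Rev. A \textbf{76} (2007) 022304.

\medskip\noindent
[Cou] B. Courcelle, A multivariate interlace polynomial, arXiv:cs/0702016, 2007.

\medskip\noindent
[DW] A. Dahlberg, S. Wehner, Transforming graph states using single-qubit operations, Phil.
Trans. R. Soc. A \textbf{376} (2018) 20170325.

\medskip\noindent
[DE] J. Draisma, R. Eggermont, Pl\"{u}cker varieties and higher secants of Sato's
Grassmannians, J. reine angew. Math. \textbf{737} (2018) 189--215.

\medskip\noindent
[DKu] J. Draisma, J. Kuttler, Bounded-rank tensors are defined in bounded degree, Duke Math.
J. \textbf{163} (2014) 35--63.

\medskip\noindent
[DKr] Z. Dvo\v{r}\'{a}k, D. Kr\'{a}l', Classes of graphs with small rank decompositions are
$\chi$-bounded, European J. Combin. \textbf{33} (2012) 679--683.

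\medskip\noindent
[Gee] J. Geelen, \textit{Matchings, matroids and unimodular matrices}, Ph.D. thesis,
University of Waterloo, 1995.

\medskip\noindent
[GKMW] J. Geelen, O. Kwon, R. McCarty, P. Wollan, The grid theorem for vertex-minors, J.
Combin. Theory B \textbf{158} (2023) 93--116.

\medskip\noindent
[GS] K. Goodenough, M. Sales, Asymptotic entanglement in circle stabilizer states and states
forbidding arbitrary vertex-minors, arXiv:2608.21526, 2026.

\medskip\noindent
[HMPC] F. Hahn, R. McCarty, H. Poulsen Nautrup, N. Claudet, The structure of circle graph
states, arXiv:2603.08847, 2026.

\medskip\noindent
[Har+] B. Harrison, V. Iyer, O. Parekh, K. Thompson, A. Zhao, Fermionic insights into
measurement-based quantum computation: circle graph states are not universal resources,
Preprint, 2025.

\medskip\noindent
[HS] J. Heintz, C. Schnorr, Testing polynomials which are easy to compute, Proceedings of STOC
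1980, 262--272.

\medskip\noindent
[Lip] R. Lipton, New directions in testing, in \textit{Distributed Computing and
Cryptography}, DIMACS Series \textbf{2} (1991) 191--202.

\medskip\noindent
[McC] R. McCarty, \textit{Local structure for vertex-minors}, Ph.D. thesis, University of
Waterloo, 2021.

\medskip\noindent
[Mor+] C. Mora, M. Piani, A. Miyake, M. Van den Nest, W. D\"{u}r, H. Briegel, Universal
resources for approximate and stochastic measurement-based quantum computation, Phys. Rev. A
\textbf{81} (2010) 042315.

\medskip\noindent
[Oum] S. Oum, Rank-width and vertex-minors, J. Combin. Theory B \textbf{95} (2005) 79--100.

\medskip\noindent
[OS] S. Oum, P. Seymour, Approximating clique-width and branch-width, J. Combin. Theory B
\textbf{96} (2006) 514--528.

\medskip\noindent
[RB] R. Raussendorf, H. Briegel, A one-way quantum computer, Phys. Rev. Lett. \textbf{86}
(2001) 5188--5191.

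\medskip\noindent
[Sau] N. Sauer, On the density of families of sets, J. Combin. Theory A \textbf{13} (1972)
145--147.

\medskip\noindent
[Sch] J. Schwartz, Fast probabilistic algorithms for verification of polynomial identities, J.
ACM \textbf{27} (1980) 701--717.

\medskip\noindent
[Sok] A. Sokal, The multivariate Tutte polynomial (alias Potts model) for graphs and matroids,
in \textit{Surveys in Combinatorics 2005}, 173--226.

\medskip\noindent
[Val] L. Valiant, Quantum circuits that can be simulated classically in polynomial time, SIAM
J. Comput. \textbf{31} (2002) 1229--1254.

\medskip\noindent
[VDD] M. Van den Nest, J. Dehaene, B. De Moor, Graphical description of the action of local
Clifford transformations on graph states, Phys. Rev. A \textbf{69} (2004) 022316.

\medskip\noindent
[VDVB] M. Van den Nest, W. D\"{u}r, G. Vidal, H. Briegel, Classical simulation versus
universality in measurement-based quantum computation, Phys. Rev. A \textbf{75} (2007) 012337.

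\medskip\noindent
[VMDB] M. Van den Nest, A. Miyake, W. D\"{u}r, H. Briegel, Universal resources for
measurement-based quantum computation, Phys. Rev. Lett. \textbf{97} (2006) 150504.

\section{Appendix: binary codes and the Ising model}

The dichotomy has a form that does not mention quantum states. Let
$\mathcal{C}\subseteq\mathrm{GF}(2)^{E}$ be a linear code, given by a generator matrix. Its
\emph{multivariate weight enumerator} is
\[
W(\mathcal{C},w)=\sum\nolimits_{c\in\mathcal{C}}\prod\nolimits_{j\in E}w_{j}(c_{j}).
\]
For $R\subseteq E$ and complex weights outside $R$, we say that $\mathcal{C}$ \emph{realizes} the
following function on $\{0,1\}^{R}$:
\[
y\longmapsto\sum\nolimits_{c\in\mathcal{C},\ c|_{R}=y}\ \prod\nolimits_{j\notin
R}w_{j}(c_{j}).
\]

\textbf{Proposition A.1}: Assume that some function $\{0,1\}^{m}\rightarrow\mathbf{C}$ is not
realized by any code of a given family. Then, on this family, $W$ can be evaluated exactly in
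randomized polynomial time for all weights in $\mathbf{Q}(i)$.

\bigskip

\textbf{Proof}: Put the generator matrix in standard form, with information set $B$. Its
remaining columns define a bipartite graph $G$ with sides $B$ and $E-B$. The supports of the
codewords are the sets $A\cup N(A)$, for $A\subseteq B$. We let $\varphi_{j}=w_{j}$ for $j\in B$,
and
\[
\varphi_{j}=\tfrac{1}{2}\bigl(w_{j}(0)+w_{j}(1),\ w_{j}(0)-w_{j}(1)\bigr)\qquad
\text{for }j\notin B.
\]
Summing first over the vertices outside $B$ gives $Am(G,\varphi)=W(\mathcal{C},w)$.

Each map $w_{j}\mapsto\varphi_{j}$ is linear and invertible. So the functions realized on $R$
are the images of the vectors left on $R$ under an invertible linear map. If $G$ had a free set
of size $m+2^{m}$, the proof of Proposition 4 would give every vector on some set of $m$
vertices, and $\mathcal{C}$ would realize every function of $m$ bits. Hence Theorem 14 applies
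with $k=m+2^{m}$. $\square$

\bigskip

If $\mathcal{C}$ is the cut space of a graph and $w_{j}=(1+v_{j},1)$, then $W$ is the partition
function of the Ising model. Up to a power of 2, it is Sokal's multivariate Tutte polynomial
[Sok] with two spin values. So, for every class of graphs, either its cut spaces realize all
functions of Boolean arguments, or this polynomial can be evaluated on the class in randomized
polynomial time.

\end{document}
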